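\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathbb G}\newcommand{\PP}{\mathbb P}
\newcommand{\NN}{\mathbb N}\newcommand{\VV}{\mathbb V}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}\newcommand{\bg}{\mathbf g}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Pic}{\mathrm{Pic}}
\renewcommand{\Re}{\operatorname{Re}}

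\begin{document}

\title[The Noether-Lefschetz conjecture: a shorter proof]
{A shorter proof of the Noether-Lefschetz conjecture and its generalizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bergeron, Li, Millson and Moeglin showed that special cycles account for
the low degree cohomology of non-compact arithmetic manifolds of orthogonal
type, and deduced the Noether-Lefschetz conjecture. We give a shorter proof
of their theorem in its full range. One convergent integral treats cuspidal
and residual classes together, and a first order differential equation leads
from theta series to periods. Arthur's classification is used once, to
locate a pole. For the Noether-Lefschetz conjecture itself we locate this
pole without the trace formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Noether-Lefschetz conjecture}
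The moduli space of curves of genus $g\ge3$ has Picard number one. For the
moduli space $\cK_g$ of primitively quasi-polarized K3 surfaces of genus
$g$, the Picard number is unbounded as $g$ grows. A natural supply of
subvarieties of $\cK_g$ is given by the \emph{NL-cycles}, the components of
the loci where the Picard lattice of the surface jumps. Maulik and
Pandharipande \cite{MP} conjectured that the NL-divisors span
$\Pic_\Q(\cK_g)$. Bergeron, Li, Millson and Moeglin \cite{BLMM} proved more.

\begin{theorem}\label{NL}
Let $g\ge2$ and $r\le4$. The NL-cycles of codimension $r$ span
$H^{2r}(\cK_g,\Q)$. Moreover $\Pic_\Q(\cK_g)\cong H^2(\cK_g,\Q)$, so the
NL-divisors span $\Pic_\Q(\cK_g)$.
\end{theorem}

All the results stated in this introduction are theirs. Our purpose is to
prove them more simply.

\subsection{Orthogonal Shimura varieties}
By the Torelli theorem, $\cK_g$ is a connected Shimura variety for
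$\SO(19,2)$, and its NL-cycles are the special cycles defined below. Theorem
\ref{NL} then comes from the following statement.

\begin{theorem}\label{HC}
Let $Y$ be a smooth connected Shimura variety attached to a rational
quadratic space of signature $(p,2)$. For $r<\frac{p+1}3$, the special
cycles span over $\Q$ the rational classes of type $(r,r)$ in $H^{2r}(Y)$.
\end{theorem}

The compact analogue is due to Bergeron, Millson and Moeglin \cite{BMM},
and the case of Siegel threefolds to He and Hoffman \cite{HH}.

\subsection{The general theorem for arithmetic manifolds}
Let $V$ be a quadratic space over $\Q$ of signature $(p,q)$, with $q\ge1$,
and put $m=p+q$. Let $G=\SO(V)$, let $G_0$ be the identity component of
$G(\R)$, and let $D$ be the space of negative $q$-planes in $V_\R$. For a
neat compact open subgroup $K\subset G(\A_f)$ put
$$\Gamma=G(\Q)\cap G_0K,\qquad Y=\Gamma\backslash D .$$

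Suppose that $x\in V^r$ has positive definite Gram matrix $(x,x)$. The
planes orthogonal to $x$ form a submanifold $D_x$ of codimension $rq$. We
orient the $D_x$ compatibly with the action of $G_0$. A \emph{special cycle}
is a linear combination of the cycles $Z_x=\Gamma_x\backslash D_x$ in $Y$.
The \emph{weighted} special cycles are the finite sums
$$Z(T,\varphi_f)=\sum_{x\in\Gamma\backslash V^r,\ (x,x)=T}\varphi_f(x)Z_x,$$
where $T$ is positive definite and $\varphi_f\in\cS(V(\A_f)^r)$ is
$\Gamma$-invariant with rational values.

Fix a base point $V_\R=V_+\oplus V_-$ of $D$, with stabilizer
$K_0=\SO(p)\times\SO(q)$ and complexified tangent space
$\fp=(V_+\otimes V_-)_\C$. For $2r<p$, choose an isotropic subspace
$U\subset V_{+,\C}$ of dimension $r$. The line $\wedge^{rq}(U\otimes V_-)$
generates an irreducible $K_0$-module $\mu\subset\wedge^{rq}\fp$. Let
$\cH^{rq}$ be the space of square integrable harmonic $rq$-forms on $Y$, and
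$\cH^{r\times q}$ the subspace of forms that vanish on $\mu^\perp$. The
image of $\cH^{r\times q}$ in cohomology is the space
$\bar H^{r\times q}(Y)$ of \cite{BLMM}. As there, the \emph{primitive part}
of an element of $\cH^{rq}$ is its projection to $\cH^{r\times q}$.

\begin{theorem}\label{main}
Let $1\le r<\min\{\frac{m-1}3,\frac p2\}$. The Poincar\'e dual of each
weighted special cycle $Z$ of codimension $rq$ is represented by a form
$\omega_Z\in\cH^{rq}$, and the primitive parts of the $\omega_Z$ span
$\cH^{r\times q}$. In particular their classes span
$\bar H^{r\times q}(Y)$.
\end{theorem}

\begin{corollary}\label{hyp}
If $q=1$ and $r<p/3$, the totally geodesic cycles of codimension $r$ span
$H^r(Y,\Q)$.
\end{corollary}

\subsection{Earlier work and the present proof}
The proof in \cite{BMM,BLMM} runs as follows. Arthur's classification gives
a pole of the standard $L$-function. A cuspidal representation with this
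pole is a theta lift, by work of Kudla and Rallis \cite{KR94}, Moeglin
\cite{Mo}, and Ginzburg, Jiang and Soudry \cite{GJS}. Residual
representations are the main concern of \cite{BLMM}. They are treated through
Moeglin's description of the residual spectrum, normalized intertwining
operators, and an induction along the Rallis tower. Finally, Howe duality and
a computation in the Fock model reduce general theta lifts to those of Kudla
and Millson \cite{KM}.

We keep the first step and replace the others by two lemmas.
Lemma \ref{growth} shows that the doubling integral converges near the pole
for \emph{every} square integrable automorphic form, provided that the section
is supported on the open orbit at one prime. So the residual spectrum needs
no separate study. Lemma \ref{local} shows that a form of type $r\times q$
which pairs non-trivially with any theta series has a non-zero period on a
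special cycle. So we never have to identify a representation as a theta lift.

Two substantial global theorems are quoted, and both also underlie the
original proof: Arthur's classification (Theorem \ref{Arthur}) and the first
term identity of the regularized Siegel--Weil formula (Theorem \ref{SW}).
We state the former with the description of real packets that is now
available. The resulting economy in Section \ref{coh} was pointed out by
Arancibia, Moeglin and Renard \cite{AMR} and is not ours. We do not remove
Arthur's classification from Theorem \ref{main} in general. We do remove it
from the Noether-Lefschetz conjecture.

For cusp forms, the closest precedent of Section \ref{theta} is the argument
of Gan and Takeda \cite{GT}. Sections supported on the open orbit are a
standard device of the doubling method \cite{PSR}, usually employed to
simplify the ramified factors. The functions that appear in Lemma \ref{local}
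are familiar from the discrete series of Stiefel manifolds; see \cite{TW},
and \cite{MS} for $r=1$. Section \ref{div} adapts ideas of Howe \cite{Ho} on
forms of low rank and of Piatetski-Shapiro \cite{PS} on $\mathrm{PGSp}_4$.

\subsection{Outline}
Section \ref{not} records the growth estimates that we need. Sections
\ref{art} and \ref{coh} produce the pole. Sections \ref{eis} and \ref{theta}
turn it into a non-zero pairing with a theta series. Section \ref{cyc} proves
Theorem \ref{main} and its consequences. Section \ref{div}, which is not
needed for these, replaces Arthur's classification in the case of divisors.

\section{Notation and conventions}\label{not}

\subsection{General notation}
From now on $r\ge1$, $p\ge2r+1$ and $m\ge3r+2$. We write
$[H]=H(\Q)\backslash H(\A)$, and $\fg$ for the complexified Lie algebra of
$G$. The Euclidean norm on $V_\R^r$ attached to the base point is $|x|$. A
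quadratic Hecke character $\eta$, possibly trivial, is viewed as a character
of $G(\A)$ through the spinor norm. For $\varphi\in\cS(V(\A)^r)$ put
$$\Theta_\varphi(g)=\sum_{x\in V^r}\varphi(g^{-1}x),\qquad g\in G(\A).$$

\subsection{Reduction theory}
Let $w\le q$ be the Witt index of $V$. Choose mutually orthogonal hyperbolic
pairs $e_i,e_i'$ for $1\le i\le w$, and put
$X_d=\langle e_1,\dots,e_d\rangle$. Let $A^+\subset G_0$ consist of the maps
$a:e_i\mapsto t_ie_i$, $e_i'\mapsto t_i^{-1}e_i'$, trivial on the orthogonal
complement, with $t_1\ge\dots\ge t_w\ge1$. We use the coordinates
$\beta_d=t_d/t_{d+1}\ge1$, where $t_{w+1}=1$, and set
$$\Xi(a)=\prod_it_i=\prod_d\beta_d^{\,d},\qquad
\delta(a)=\prod_it_i^{m-2i}=\prod_d\beta_d^{\,d(m-d-1)}.$$
Then $G(\A)=G(\Q)A^+\Omega$ with $\Omega$ compact, and the measure on $[G]$
is dominated by $\delta^{-1}\prod d\beta_d/\beta_d$. (If $m=2w$ one needs a
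second such set, with $e_w$ and $e_w'$ exchanged. It is treated in the same
way.) Since $2r+1\le p$ and $d\le q$,
\begin{equation}\label{key}
\Xi^{2r}\delta^{-1}=\prod_d\beta_d^{\,d(2r+1+d-m)}\le1 .
\end{equation}
All the exponents are negative, except when $p=2r+1$ and $d=q$.

Let $k$ vary in any compact subset of $G(\A)$. Counting lattice points gives
\begin{equation}\label{count}
\sum_{x\in V^r}|\varphi((ak)^{-1}x)|\ll\Xi(a)^r .
\end{equation}
For a square integrable automorphic form $\phi$ there is $\epsilon>0$ with
\begin{equation}\label{L2}
|\phi(ak)|\ll\delta(a)^{1/2}\,\Xi(a)^{-2\epsilon},
\end{equation}
by Langlands' criterion \cite[I.4.1, I.4.11]{MW}. By \eqref{key},
\emph{the product of $\phi$ and any function that is $O(\Xi^{r+\epsilon})$
is integrable on $[G]$}. This applies in particular to $\phi\,\Theta_\varphi$.

\section{Arthur's classification}\label{art}

This section states the part of the classification that we use. We write
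$R_a$ for the irreducible representation of $\mathrm{SL}_2(\C)$ of dimension
$a$, and $A_\fq$ for the Vogan--Zuckerman module of a $\theta$-stable
parabolic subalgebra $\fq=\fl\oplus\fu$ \cite{VZ}.

\begin{theorem}\label{Arthur}
Let $\pi\subset L^2([G])$ be irreducible, and suppose that $\pi_\infty$ has
the infinitesimal character of the trivial representation. There is a formal
sum $\Psi=\boxplus_i\,\sigma_i\boxtimes R_{a_i}$, with $\sigma_i$ self-dual
unitary cuspidal on $\GL(d_i)$ and $\sum d_ia_i=2[m/2]$, such that:
\begin{enumerate}
\item For $\eta$ quadratic and $S$ a large finite set of places,
$$L^S(s,\pi\otimes\eta)=\prod_i\prod_{j=1}^{a_i}
L^S\bigl(s+\tfrac{a_i+1}2-j,\ \sigma_i\otimes\eta\bigr).$$
\item $\pi_\infty$ lies in the Adams--Johnson packet of $\Psi_\infty$. Thus
$\pi_\infty|_{G_0}$ contains a module $A_{\fq'}$ with
$\fl'=\prod_j\mathfrak{gl}_{b_j}\times\mathfrak{so}_n$, and the summands of
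$\Psi_\infty$ are: one term $\rho_j\boxtimes R_{b_j}$ with $\dim\rho_j=2$ for
each $j$; a term $\varepsilon\boxtimes R_{n-1}$ if $n\ge2$; and a term
$\varepsilon'\boxtimes R_1$ if $n\ge2$ is even. Here
$\varepsilon,\varepsilon'$ are characters.
\end{enumerate}
\end{theorem}

For quasi-split $G$ this is \cite[Theorem 1.5.2]{Ar} together with the
description of the real packets in \cite{AMR,MR2}. The passage to inner forms
is standard; see \cite[\S4]{Ta} and \cite[\S2.3]{MR1}. Namely, at a regular
infinitesimal character the discrete part of the trace formula is the trace on
the discrete spectrum. By stabilization and \cite[Theorem 4.1.2]{Ar}, its part
with given Satake parameters is a combination of transfers of the stable
characters of a single $\Psi$. At the real place these transfers are supported
on the Adams--Johnson packet \cite{AJ,MR2}. The auxiliary results assumed in
\cite{Ar} are supplied by \cite{AGI,HD}.

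\section{Cohomological representations of orthogonal groups}\label{coh}

In this section we recall the representation attached to the type
$r\times q$ and locate the pole of the $L$-function.

\subsection{The module $\Pi_r$}
Let $\fq$ be the stabilizer of $U$, so that
$\fl=\mathfrak{gl}_r\times\mathfrak{so}_{m-2r}$ and
$\fu\cap\fp=U\otimes V_-$. Put $\Pi_r=A_\fq$. By \cite{VZ} and Kuga's lemma,
$\Pi_r$ contains $\mu$ once, and restriction to $\mu$ gives
$$\mathrm{Hom}_{\fg,K_0}\bigl(\Pi_r,L^2(\Gamma\backslash G_0)^\infty\bigr)
=\cH^{r\times q}.$$
The group $\SO(q)$ acts trivially on $\mu$, and $\SO(p)$ acts with highest
weight $(q,\dots,q,0,\dots,0)$, where $q$ occurs $r$ times. The other highest
weights of $\Pi_r$ are obtained by adding weights of $\fu\cap\fp$
\cite[Theorem 2.5]{VZ}. With the interlacing rule for
$\SO(n)\supset\SO(n-1)$, this gives:
\begin{itemize}
\item[(K1)] Every $\SO(p)$-type of $\Pi_r$ has highest weight
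$(\lambda_1,\dots,\lambda_r,0,\dots,0)$ with all $\lambda_i\ge q$, and occurs
with finite multiplicity.
\item[(K2)] $\Pi_r$ has no non-zero vector fixed by $\SO(p-r+1)$. The vectors
of $\mu$ fixed by $\SO(p-r)$ form a line.
\end{itemize}
We say that an irreducible $\pi\subset L^2([G])$ has \emph{type $r$} if
$\pi_\infty|_{G_0}$ contains $\Pi_r$. This restriction is then
$\Pi_r$-isotypic, because $\mathrm O(p)\times\mathrm O(q)$ preserves $\mu$.

\subsection{The pole}

\begin{proposition}\label{pole}
If $\pi$ has type $r$, there is a quadratic character $\eta$ such that
$L^S(s,\pi\otimes\eta)$ has a pole at $s=m/2-r$ for all large $S$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{Arthur}. Since $A_{\fq'}\cong A_\fq$, we may assume that
$\fu'\cap\fp=\fu\cap\fp$, and hence that $\fl'\cap\fp=\fl\cap\fp$. This space
generates $\mathfrak{so}_{m-2r}$, which is therefore an ideal of $\fl'$. It
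has only one non-trivial irreducible constituent in $V_\C$, whereas a factor
$\mathfrak{gl}_{b_j}$ would contribute two. So $n=m-2r$.

Put $a=m-2r-1$. Our hypotheses give $a>r$ and $3a>m$. As $\sum b_j=r$, the
only summand of $\Psi_\infty$ that involves an $R_b$ with $b\ge a$ is
$\varepsilon\boxtimes R_a$. Hence $\Psi$ has a summand $\eta\boxtimes R_a$
with $\eta$ a quadratic character, and $a_i<a$ for all the others. At
$s=(a+1)/2$, one factor in Theorem \ref{Arthur}(1) is $\zeta^S$ at its pole.
The other factors are evaluated at real points larger than $1$, where their
Euler products converge absolutely \cite{JSh}.
\end{proof}

\section{Eisenstein series on the doubled group}\label{eis}

In this section we show that the doubling integral of Piatetski-Shapiro and
Rallis detects this pole whether or not $\pi$ is cuspidal.

\subsection{Eisenstein series}
Let $\VV=V\oplus V$, with the form negated on the first copy. Let
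$\GG=\SO(\VV)\supset G\times G$, and let $\PP$ be the stabilizer of the
diagonal $V^\Delta$. Put
$$\rho=\tfrac{m-1}2,\qquad s_r=\rho-r>0 .$$
We consider factorizable functions $\Phi_s$ on $\GG(\A)$ such that
$\Phi_s(b\bg)=|\det(b|V^\Delta)|^{s+\rho}\Phi_s(\bg)$ for $b\in\PP(\A)$. We
take them finite under a maximal compact subgroup containing $K_0\times K_0$,
and independent of $s$ on that subgroup. The series
$$E(\bg,s)=\sum_{\gamma\in\PP(\Q)\backslash\GG(\Q)}\Phi_s(\gamma\bg)$$
continues meromorphically. Once its poles are cleared, it has uniform moderate
growth, locally uniformly in $s$ \cite{MW,BL}.

The map $\gamma\mapsto W=\gamma^{-1}V^\Delta$ identifies $\PP\backslash\GG$
with one family of maximal isotropic subspaces. Those with
$W\cap(0\oplus V)=0$ form the open orbit of $G\times G$, on which $1\times G$
acts simply transitively. We call $\Phi$ \emph{open} if one of its finite
components is supported on this orbit.

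\begin{lemma}\label{growth}
Let $\Phi$ be open and fix $g_1\in G(\A)$. Let $s$ vary in a compact set, and
let $c(s)$ be a polynomial that clears the poles of $E$ there. Then
$$|c(s)E((g_1,ak),s)|\ll\Xi(a)^{\rho-\Re s}\qquad(a\in A^+,\ k\in\Omega).$$
\end{lemma}

\begin{proof}
Place $X_d$ in the second copy of $V$. Let $\NN_d$ be the unipotent radical
of its stabilizer in $\GG$, and $E_d$ the constant term of $E$ along $\NN_d$.
We claim that
\begin{equation}\label{const}
\Xi(a)^{s-\rho}E_d((g_1,ak),s)\quad\text{does not depend on }\beta_d.
\end{equation}
We may take $\Re s$ large. As $\Phi$ is open and $\NN_d$ preserves $X_d$,
only the subspaces $W$ with $W\cap X_d=0$ contribute. Each of them is
$\NN_d(\Q)$-conjugate to $X_d'\oplus W'$, where
$X_d'=\langle e_1',\dots,e_d'\rangle$ and $W'$ is maximal isotropic in
$\VV_d=(X_d\oplus X_d')^\perp$. So $E_d(\bg,s)$ is a sum over $W'$ of integrals
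$$\int_{\exp(X_d\wedge W')(\A)\backslash\NN_d(\A)}
\Phi_s(\gamma_{W'}\,n\bg)\,dn .$$
Multiplying $\beta_d$ by $t$ multiplies $\bg$ on the left by the element that
scales $X_d$ by $t$ and $X_d'$ by $t^{-1}$. This element preserves
$X_d'\oplus W'$ and has determinant $t^{-d}$ there. Its Jacobian on the domain
of integration, which is $\wedge^2X_d\oplus X_d\otimes(\VV_d/W')$, equals
$t^{d(d-1)+d(m-d)}=t^{2d\rho}$. Each integral is thus multiplied by
$t^{d(\rho-s)}$. This proves \eqref{const}.

Put $f(\beta)=\Xi(a)^{s-\rho}c(s)E((g_1,ak),s)$. For
$J\subset\{1,\dots,w\}$ let
$\partial_J=\prod_{d\in J}\beta_d\,\partial/\partial\beta_d$. The points
$(1,a)$ lie in a positive chamber of $\GG$, and $\beta_d$ is the simple root
that defines $\NN_d$. Hence $c(s)(E-E_d)$ and its derivatives are
$O(\beta_d^{-N}\Xi^C)$ for every $N$, with $C$ independent of $N$
\cite[I.2.10--12]{MW}. By \eqref{const}, a bound of the same form holds for
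$\partial_Jf$ whenever $d\in J$. On the face where $\beta_d=1$ for
$d\notin J$, apply it with the largest coordinate. We find that $\partial_Jf$
decreases rapidly on that face. By the fundamental theorem of calculus,
$$f(\beta)=\sum_J\int_{\prod_{d\in J}[1,\beta_d]}(\partial_Jf)(\beta')
\prod_{d\in J}\frac{d\beta'_d}{\beta'_d},$$
where the $J$-th integral is taken on that face. So $f$ is bounded, uniformly
in $k$ and $s$.
\end{proof}

\subsection{The doubling integral}
We need two local facts \cite{PSR,KR90,LR} about the operators
$$I_v(s)=\int_{G(\Q_v)}\Phi_{v,s}(1,g)\,\pi_v(g)\,dg .$$
For unramified data, $I_v(s)$ multiplies the spherical vector by
$L(s+\frac12,\pi_v)/d_v(s)$, where
$d_v(s)=\prod_{j=1}^{[m/2]}\zeta_v(2s+m+1-2j)$. At the real place,
$I_\infty(s)\phi_\infty$ continues meromorphically for $K_0$-finite
$\phi_\infty$, and one can choose $\Phi_\infty$ and $\phi_\infty$ so that it
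has no zero at a prescribed point.

\begin{proposition}\label{res}
Let $\pi\subset L^2([G])$ be irreducible, and suppose that $L^S(s,\pi)$ has
a pole at $m/2-r$ for all large $S$. There are an open $\Phi$ and a form
$\phi\in\pi$ such that
$$g_1\longmapsto\int_{[G]}\operatorname{Res}_{s=s_r}E((g_1,g),s)\,\phi(g)\,dg$$
is a non-zero element of $\pi$. The integral converges absolutely.
\end{proposition}

\begin{proof}
Let $S$ be large and contain a prime. Take unramified data outside $S$, and
real data with no zero at $s_r$. At the primes in $S$, take $\Phi_v$ supported
on the open orbit, with $\Phi_{v,s}(1,\cdot)$ the normalized characteristic
function of a small compact open subgroup that fixes $\phi_v$. For $\Re s$
large we have $E((g_1,g),s)=\sum_{\gamma\in G(\Q)}\Phi_s(1,g_1^{-1}\gamma g)$,
and therefore
$$\int_{[G]}E((g_1,g),s)\,\phi(g)\,dg
=\frac{L^S(s+\frac12,\pi)}{d^S(s)}\,(I_\infty(s)\phi)(g_1).$$
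For $\Re s>s_r-\epsilon$ the bound of Lemma \ref{growth} is
$O(\Xi^{r+\epsilon})$. By Section \ref{not}, the identity persists in this
half-plane, and residues may be taken under the integral sign. The product
$d^S(s_r)$ converges absolutely, so the right side has a pole at $s_r$. The
poles of $E$ in $\Re s>0$ are simple \cite{KR90}, and the result follows.
\end{proof}

\section{Theta series for orthogonal groups}\label{theta}

In this section we prove that theta series detect all forms of type $r$.

\subsection{The Siegel--Weil formula}
Let $\omega$ be the Weil representation of $\GG(\A)\times\Sp_{2r}(\A)$ on
$\cS(\VV(\A)^r)$. The group $\GG$ acts linearly, and an element $b$ of the
Siegel Levi subgroup $\GL_r$ acts by
$\varphi(x)\mapsto|\det b|^m\varphi(xb)$. Put
$\theta(\bg,h;\varphi)=\sum_{x\in\VV^r}(\omega(\bg,h)\varphi)(x)$.

\begin{theorem}[\cite{KR94,Mo,JS}]\label{SW}
For every $\Phi$ there is $\varphi\in\cS(\VV(\A)^r)$ such that
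$\theta(\bg,h;\varphi)$ decreases rapidly in $h$, locally uniformly in $\bg$,
and
$$\operatorname{Res}_{s=s_r}E(\bg,s)
=\int_{[\Sp_{2r}]}\theta(\bg,h;\varphi)\,dh .$$
\end{theorem}

Here the regularizing operator has been absorbed in $\varphi$. The formula is
often stated by saying that each regularized theta integral is a residue
\cite[\S3]{GT}. All residues arise in this way, since for the special
orthogonal group they form an irreducible representation; see \cite{Mo} and
\cite[\S6]{GQT}.

\subsection{A non-vanishing theorem}

\begin{theorem}\label{detect}
Let $\phi\ne0$ be an automorphic form in the $\Pi_r$-isotypic part of
$L^2([G])$. There are a quadratic character $\eta$ and
$\varphi\in\cS(V(\A)^r)$ with $\int_{[G]}\phi\,\eta\,\Theta_\varphi\ne0$.
\end{theorem}

\begin{proof}
The automorphic forms in this isotypic part make up an admissible unitary
module, which is therefore semisimple. Those for which all the integrals
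vanish form a submodule. So it suffices to find one non-zero integral on each
$\pi$ of type $r$. After twisting $\pi$ as in Proposition \ref{pole}, we may
apply Proposition \ref{res}; let $\Phi$ and $\phi$ be as there.

By decomposing $\Phi_\infty$, we may assume that it is isotypic, of type
$\lambda$ say, under $\SO(p)$ in the \emph{first} copy of $G$. The non-zero
element of $\pi$ in Proposition \ref{res} then has type $\lambda$, so
$\lambda$ occurs in $\Pi_r$. Fix $g_1$ at which that element is non-zero. Take
$\varphi$ from Theorem \ref{SW} and replace it by its $\lambda$-isotypic part.
The formula of that theorem remains true.

Write the elements of $\VV^r$ as pairs $(x',x)$. If the components of
$x'_\infty$ are linearly dependent, they are fixed by a conjugate of
$\SO(p-r+1)$. By (K2), every $\omega(h)\varphi$ vanishes at such points. Now
let $h=bk'$ lie in a Siegel set, with
$b=\mathrm{diag}(b_1\ge\dots\ge b_r\ge1)$ and $k'$ in a compact set. In each
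non-zero term of $\theta((g_1,ak),h;\varphi)$, the first component of $x'$ is
a non-zero vector of a fixed lattice, and it is multiplied by $b_1$. Together
with \eqref{count} for the sum over $x$, this gives
$$|\theta((g_1,ak),h;\varphi)|\ll b_1^{-N}\,\Xi(a)^r\qquad\text{for every }N.$$
We may therefore exchange the integrals over $[G]$ and $[\Sp_{2r}]$. It follows
that $\int_{[G]}\theta((g_1,g),h;\varphi)\phi(g)\,dg\ne0$ for some $h$. As a
function of $g$, this theta function is $\Theta_{\varphi'}$, where
$\varphi'(x)=\sum_{x'\in V^r}(\omega(h)\varphi)(g_1^{-1}x',x)$.
\end{proof}

\section{Special cycles on arithmetic manifolds}\label{cyc}

In this section we unfold the integral of Theorem \ref{detect} into periods
and prove the results of the introduction.

\subsection{Functions of type $r$ on an orbit}
Each $G_0$-orbit $\cO\subset V_\R^r$ has an invariant measure $d\nu$. Indeed,
by Witt's theorem an orbit of linearly independent tuples is a component of a
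fibre of the submersion $x\mapsto T=(x,x)$, and we take $d\nu=dx/dT$. A
general orbit is isomorphic to one of these for a smaller $r$.

\begin{lemma}\label{local}
Let $v\mapsto F_v$ be a non-zero $(\fg,K_0)$-map $\Pi_r\to C^\infty(\cO)$. Put
$\|F\|^2=\sum|F_v|^2$, where $v$ runs over an orthonormal basis of $\mu$, and
suppose that $\int_\cO\|F\|e^{-|x|^2}d\nu<\infty$. Then the Gram matrix $T$ of
$\cO$ is positive definite, and $\|F\|$ vanishes nowhere.
\end{lemma}

\begin{proof}
Let $y\in V_+^r$ be the projection of $x$, and put $M=(y,y)$. By (K2),
$\|F\|=0$ where $\det M=0$. We first show that on the open set
$\cO'=\{\det M\ne0\}$,
\begin{equation}\label{ode}
\|F\|=C\,(\det M)^{-(m-r-1)/2}\quad\text{with $C$ locally constant.}
\end{equation}

In orthonormal coordinates on $V_+$, put
$\Delta_{kl}=\sum_a\partial_{ak}\partial_{al}$ and
$E_{kl}=\sum_ay_{ak}\partial_{al}$, where $1\le k,l\le r$. Call a polynomial
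harmonic if all the $\Delta_{kl}$ kill it. Since $p>2r$, the $\SO(p)$-types
$\lambda$ of the homogeneous harmonic polynomials of degree $n$ satisfy
$\sum\lambda_i=n$ \cite{KV}. We realize $\mu$ as the module generated by
$\det((y_i,\zeta_j))^q$, where $\zeta$ is a basis of $U$. Its elements $P$ are
harmonic and satisfy $P(yb)=(\det b)^qP(y)$. Hence $E_{kl}P=q\delta_{kl}P$,
and the sum of $|P(y)|^2$ over an orthonormal basis is a positive multiple of
$(\det M)^q$. By (K2), on $\cO'$ we have
$$F_P(x)=c(x)P(y)$$
with $c$ smooth and $\SO(p)$-invariant.

Fix $e\in V_-$. For $u\in V_+$ let $X\in\fp$ be the vector field
$x_i\mapsto(x_i,u)e+w_iu$, where $w_i=-(x_i,e)$. The number $Xc(x)$ is linear
in $u$ and invariant under the stabilizer $\SO(p-r)$ of $y$. As $p-r\ge2$, it
equals $\sum_ic_i\,(u,y_i)$ for some $\SO(p)$-invariant functions $c_i$. Write
$P_j$ for the derivative of $P$ in the variable $y_j$ along $u$. Then
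$$XF_P=\sum_ic_i\,(u,y_i)P+c\sum_jw_jP_j .$$
The $P_j$ are harmonic, and $E_{kl}P_j=q\delta_{kl}P_j-\delta_{kj}P_l$. With
$2\kappa=p+2q-r-1$, the Leibniz rule gives
$$\Delta_{kl}\bigl((u,y_i)P\bigr)=\delta_{ik}P_l+\delta_{il}P_k,\qquad
\Delta_{kl}\sum_jM_{ij}P_j=2\kappa\,(\delta_{ik}P_l+\delta_{il}P_k).$$
So $(u,y_i)P-\frac1{2\kappa}\sum_jM_{ij}P_j$ is harmonic of degree $rq+1$. On
an $\SO(p)$-orbit the functions $c,c_i,w_i,M$ are constant. There $XF_P$ is
the sum of a harmonic polynomial of degree $rq+1$ and of
$$\sum_j\Bigl(cw_j+\frac1{2\kappa}\sum_ic_iM_{ij}\Bigr)P_j ,$$
which is harmonic of degree $rq-1$. By (K1) this last sum vanishes, for all
$u$ and $P$. At a given point take $u=y_k$, so that $P_j=q\delta_{jk}P$ there.
We obtain $c_i=-2\kappa c\sum_j(M^{-1})_{ij}w_j$. On the other hand
$X\log\det M=2\sum_{i,j}(u,y_i)(M^{-1})_{ij}w_j$. Thus $X$ kills
$c\,(\det M)^\kappa$. As $\fp$ generates $\fg$, this function is locally
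constant, and \eqref{ode} follows.

Since $\mu$ generates $\Pi_r$, we have $C\ne0$ on some component of $\cO'$.
By \eqref{ode} and the continuity of $\|F\|$, that component has no boundary
point in $\cO$. So it is all of $\cO$, and $\|F\|$ vanishes nowhere. In
particular the $x_i$ are independent. Their span contains no negative vector,
since $G_0$ could move such a vector into $V_-$. Hence $T\ge0$.

Suppose that $T$ has a null vector. For $t>0$ let $b_t\in\GL_r(\R)$ multiply
this vector by $t$ and fix its Euclidean orthogonal complement. The map
$x\mapsto xb_t$ preserves $\cO$. It multiplies $d\nu=dx/dT$ by $t^{m-r-1}$,
and by \eqref{ode} it multiplies $\|F\|$ by $t^{-(m-r-1)}$. So
$\int\|F\|e^{-|xb_t|^2}d\nu$ is finite and independent of $t$. This is absurd,
because the integrand decreases strictly with $t$.
\end{proof}

\subsection{Periods and classes of special cycles}
Let $x\in V^r$, and let $G_x$ be its stabilizer in $G_0$. Let $\phi$ be a
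square integrable automorphic form on $\Gamma\backslash G_0$, and
$B\subset G_0$ a compact set. The function $\sup_{b\in B}|\phi(\cdot\,b)|$
still satisfies \eqref{L2}. Its integral against
$\sum_{x'\in\Gamma x}e^{-|g^{-1}x'|^2}$ is therefore finite. Unfolding, we get
\begin{equation}\label{conv}
\int_{G_x\backslash G_0}e^{-|g^{-1}x|^2}
\int_{\Gamma_x\backslash G_x}\sup_{b\in B}|\phi(hgb)|\,dh\,dg<\infty .
\end{equation}
In particular the periods $\int_{\Gamma_x\backslash G_x}\phi(hg)\,dh$ converge,
and may be differentiated in $g$ under the integral sign.

\begin{lemma}\label{class}
The Poincar\'e dual of $Z=Z(T,\varphi_f)$ is represented by a form
$\omega_Z\in\cH^{rq}$ such that $\int_Y\omega_Z\wedge*\alpha=\int_Z*\alpha$ for
all $\alpha\in\cH^{rq}$.
\end{lemma}

\begin{proof}
The real tuples with Gram matrix $T$ form one orbit $\cO$. Choose a
$G_0$-equivariant family of Thom forms $\tau_x$ of the $D_x$, for $x\in\cO$,
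supported in tubes of radius one. The locally finite sum
$\tau=\sum\varphi_f(x)\tau_x$ over $x\in V^r\cap\cO$ is a closed form dual to
$Z$. On the tube around $Z_x$, the radial homotopy writes the closed form
$*\alpha$ as the pull-back of $*\alpha|_{Z_x}$ plus $d\gamma$. All these forms
are integrable on the tube by \eqref{conv}. Stokes' theorem for integrable
forms on the complete manifold $\Gamma_x\backslash D$ then gives
$\int_Y\tau\wedge*\alpha=\int_Z*\alpha$.

A closed square integrable form is cohomologous to its harmonic projection.
So if $\tau$ is square integrable, we take this projection for $\omega_Z$. The
coefficients of $\tau_x$ at $g$ are compactly supported functions of
$g^{-1}x\in\cO$. Extend them to functions $\varphi_\infty\in C_c^\infty(V_\R^r)$
supported close to $\cO$. The rational points in the support of $\varphi_f$
have a discrete set of Gram matrices, so the coefficients of $\tau$ are the
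series $\Theta_{\varphi_\infty\otimes\varphi_f}$. By \eqref{key} and
\eqref{count}, they are square integrable unless $p=2r+1$ and $w=q$.

In this remaining case $q\ge r+1\ge2$, and we regularize in the manner of
\cite{KR94}. Let $z$ be the central element of $U(\fg)$ that corresponds to
the product of all the roots, scaled to act by $1$ on the trivial
representation. By Wigner's lemma \cite[I.4]{BW}, $z\tau$ has the same class as
$\tau$ and the same pairings with $\cH^{rq}$. For $v\in(X_q^\perp)_\R^r$, the
function
$$g\longmapsto\int_{(X_q)_\R^r}\varphi_\infty(g^{-1}(u+v))\,du$$
is left invariant under the unipotent radical of the stabilizer of $X_q$.
Under $\GL(X_q)$ it transforms by $|\det|^r$, which is the square root of the
modulus character. The centre of $U(\fg)$ thus acts on it through parameters
whose first $q$ coordinates are $\frac{q-1}2,\dots,-\frac{q-1}2$. These are
singular, so $z$ kills the function. Now apply Poisson summation along $X_q^r$
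to $\Theta_{z\varphi_\infty\otimes\varphi_f}(ak)$. The terms with zero dual
variable and zero component along the $e_i'$ vanish, by what we have just
seen. In the other terms some coordinate is dilated by at least $t_q=\beta_q$.
Hence $z\tau=O(\Xi^r\beta_q^{-1})$. It is square integrable by \eqref{key},
and we take its harmonic projection.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $0\ne\alpha\in\cH^{r\times q}$. By Lemma \ref{class}, it suffices to find a
weighted cycle $Z$ with $\int_Z*\alpha\ne0$. By linearity we may allow complex
weights.

Let $v\mapsto\phi_v$ be the embedding of $\Pi_r$ defined by $\alpha$, and fix
$0\ne v\in\mu$. Extend $\phi_v$ by zero from $\Gamma\backslash G_0$ to $[G]/K$.
Theorem \ref{detect} gives $\eta$ and $\varphi=\varphi_\infty\otimes\varphi_f$.
Replace $\varphi_f$ by $\int_K\eta(k)\,k\varphi_f\,dk$. This function is
$\Gamma$-invariant, because $\eta$ is trivial on $G(\Q)$ and on $G_0$. We get
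$$0\ne\int_{\Gamma\backslash G_0}\phi_v\,\Theta_\varphi
=\sum_{x\in\Gamma\backslash V^r}\varphi_f(x)
\int_{G_0x}F^x_v\,\varphi_\infty\,d\nu,$$
where $F^x_v(g^{-1}x)=\int_{\Gamma_x\backslash G_x}\phi_v(hg)\,dh$. By
\eqref{conv}, each $F^x$ is a $(\fg,K_0)$-map satisfying the integrability
condition of Lemma \ref{local}. Hence $F^x=0$ unless $(x,x)$ is positive
definite. So for some positive definite $T$ the map
$$F=\sum_{x\in\Gamma\backslash V^r,\ (x,x)=T}\varphi_f(x)F^x$$
is non-zero. Choose $x_0\in V_+^r$ with Gram matrix $T$. By Lemma \ref{local}
again, $v\mapsto F_v(x_0)$ is a non-zero linear form on $\mu$. It is invariant
under $\SO(p-r)$, so it is non-zero on the fixed line of (K2).

The normal space to $D_{x_0}$ at the base point is
$\langle x_0\rangle\otimes V_-$. Let $v_0$ be the projection to $\mu$ of its
unit volume element. The vector $v_0$ is fixed by $\SO(p-r)$. It is non-zero,
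because its pairing with $\wedge^{rq}(U\otimes V_-)$ is a non-zero multiple of
$\det((x_{0,i},\zeta_j))^q$, which does not vanish for a suitable choice of
$U$. Hence $F_{v_0}(x_0)\ne0$. By the definition of the Hodge star,
$F_{v_0}(x_0)$ is a non-zero multiple of $\int_{Z(T,\varphi_f)}*\alpha$. \qed

\subsection{Hyperbolic manifolds and Shimura varieties}
The remaining deductions are those of \cite{BLMM}. The case $r=0$ is trivial.

\begin{proof}[Proof of Corollary \ref{hyp}]
For $q=1$ we have $\mu=\wedge^r\fp$. Since $r\le[p/2]-1$, the space $\cH^r$
maps onto $H^r(Y,\C)$ \cite[Theorem 6.2]{Zu}. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HC}]
The image of $\cH^{2r}$ is the part of weight $2r$ of $H^{2r}(Y)$, compatibly
with Hodge types, and it is all of $H^{2r}(Y)$ if $2r<p-1$
\cite{Lo,SS}, \cite[\S5]{HZ}. Let $C^r$ be the complex span of the classes of
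the $Z_x$, for $x\in V^r$. These classes are rational, so it is enough to show
that $C^r$ contains the image of $\cH^{r,r}$.

Let $e_2$ be the Euler class, which is a multiple of the K\"ahler class. It is
the constant term of a modular form of weight $m/2$ whose other coefficients
lie in $C^1$ \cite{KM}. A constant modular form of positive weight is zero, so
$e_2\in C^1$. Applying this on each cycle of complex codimension $r-1$ gives
$e_2C^{r-1}\subset C^r$. By \cite{VZ},
$$\cH^{r,r}=\cH^{r\times2}\oplus e_2\,\cH^{r-1,r-1}.$$
By induction, the second summand maps into $C^r$. The forms $\omega_Z$ have
type $(r,r)$, because $Z$ is a complex cycle. By Theorem \ref{main} they span
$\cH^{r,r}$ modulo the second summand.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NL}]
The space $\cK_g$ is the quotient by a finite group of some $Y$ with
$(p,q)=(19,2)$. In degrees less than $p/2$, all square integrable harmonic
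forms have type $(j,j)$ \cite{VZ}. For $r\le4$, Theorem \ref{HC} therefore
shows that special cycles span $H^{2r}(Y,\Q)$, and we push them forward to
$\cK_g$. For the same reason $H^1(Y,\Q)=0$. So
$c_1:\Pic_\Q(\cK_g)\to H^2(\cK_g,\Q)$ is injective, and it is onto by the case
$r=1$.
\end{proof}

\section{Divisors without the trace formula}\label{div}

Theorem \ref{Arthur} was used only for Proposition \ref{pole}. In this section
we prove that proposition directly when $r=1$, $q=2$ and $p\ge8$. The statement
about $\Pic_\Q(\cK_g)$ in Theorem \ref{NL} is thus independent of Arthur's
classification.

\subsection{Fourier coefficients}
Let $\pi$ have type $1$. Write $V=\Q e\oplus V_1\oplus\Q e'$, with $e,e'$ a
hyperbolic pair. Identify $\fg$ with $\wedge^2V_\C$, and let $N$ be the group
of the elements $n(u)=\exp(e\wedge u)$, for $u\in V_1$. Fix a non-trivial
character $\psi$ of $\A/\Q$. For $x\in V_1$ and a smooth vector $\phi\in\pi$,
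put
$$\ell_x(\phi)=\int_{[N]}\phi(n(u))\,\psi(-(x,u))\,du,\qquad
H_x=\SO(x^\perp\cap V_1).$$
Let $\Box\in U(\fg)$ be the Laplacian of the quadratic space $e\wedge V_1$.

\begin{lemma}\label{four}
\begin{enumerate}
\item If $(x,x)<0$, then $\ell_x=0$.
\item If $(x,x)>0$, then $\ell_x$ is invariant under the kernel of the spinor
norm in $H_x(\A)$.
\item $\Box$ does not kill $\Pi_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose the base point $V_-=\langle x,e-e'\rangle$. By continuity we may
take $\phi$ to be $K_0$-finite. The stabilizer of $x$ in $G_0$ is
$\SO_0(p,1)$. By (K1), $\phi$ generates an admissible module $M$ for this
group. Let $\mathfrak n=e\wedge(x^\perp\cap V_1)$ be its Iwasawa nilradical,
and let $a_t$ scale $e$ by $t$ and $e'$ by $t^{-1}$. The space
$M/\mathfrak nM$ has finite dimension, and each $\ell_x\circ a_t$ factors
through it. Hence $\ell_x(a_t\phi)$ is a finite combination of functions
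$t^\lambda(\log t)^j$. Being a non-constant Fourier coefficient, it decreases
rapidly as $t\to\infty$. So it is zero.

(2) Consider the equivariant map $\wedge^4V_\C\to U(\fg)$ given on mutually
orthogonal vectors by
$$a\wedge b\wedge c\wedge d\longmapsto
(a\wedge b)(c\wedge d)-(a\wedge c)(b\wedge d)+(a\wedge d)(b\wedge c).$$
The image of $\wedge^4V_+$ kills all functions on $V_+$. By (K1), the
$\SO(p)$-types of $\Pi_1$ are spaces of spherical harmonics, so this image
kills $\Pi_1$. Since $\wedge^4V_\C$ is irreducible, its whole image kills
$\Pi_1$. Apply $\ell_x$ to the relation for $e\wedge x\wedge c\wedge d$, with
$c,d\in x^\perp\cap V_1$ orthogonal. Only the first term survives, and we get
$(x,x)\,\ell_x\circ(c\wedge d)=0$. Thus $\ell_x$ is invariant under the identity
component of $H_x(\R)$, as well as under $H_x(\Q)$. As $H_x$ has signature
$(p-2,1)$, strong approximation for its spin group gives (2).

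(3) Put $Q(u)=\sum_j(u\wedge u_j)(u\wedge u^j)$, for dual bases $u_j,u^j$ of
$V$. Then $\Box=Q(e)$. If $\Box$ kills $\Pi_1$, so does $Q(u)$ for every
isotropic $u$. The trace of $Q$ is a multiple of the Casimir element, which
also kills $\Pi_1$. Hence $Q=0$ on $\Pi_1$. Subtracting the traces of $Q$ on
$V_+$ and $V_-$, we find that the Casimir elements of $\SO(p)$ and $\SO(2)$
agree on $\Pi_1$. This is false on $\mu$.
\end{proof}

By (1), Fourier expansion along $N$ gives, for a constant $c\ne0$,
\begin{equation}\label{exp}
(\Box\phi)(1)=c\sum_{(x,x)>0}(x,x)\,\ell_x(\phi).
\end{equation}
By (3) and weak approximation at $\infty$, some $\ell_{x_0}$ with
$(x_0,x_0)>0$ is non-zero. By (2), the group $H_{x_0}(\A)$ acts on it through
the compact group $\A^\times/\Q^\times\A^{\times2}$. We project $\ell_{x_0}$ to
a character $\eta$ of that group and replace $\pi$ by $\pi\otimes\eta$. Then
each $\pi_v$ has a non-zero linear form that is invariant under $H_{x_0}$ and
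transforms under $N$ by $\psi((x_0,\cdot))$.

\subsection{The local components}
Let $v$ be a prime outside a large finite set $S$. Since $m\ge10$, the space
$V_v$ has an isotropic subspace $X\ni e$ of dimension $4$. The characters of
$B=\exp(\wedge^2X)$ correspond to alternating forms on $X$. Let
$\xi\in C_c^\infty(B)$ have Fourier transform supported on the non-degenerate
forms.

For $(x,x)>0$, choose a subspace $X'\subset X\cap x^\perp$ of dimension $3$
that contains $e$. By Lemma \ref{four}(2), $\ell_x$ is invariant under
$\exp(\wedge^2X')$. No non-degenerate alternating form on $X$ vanishes on $X'$,
so $\ell_x\circ\pi_v(\xi)=0$. By \eqref{exp}, $(\Box\,\pi_v(\xi)\phi)(1)=0$ for
all $\phi$. Weak approximation at $\{\infty,v\}$ gives $\Box\,\pi_v(\xi)=0$,
and Lemma \ref{four}(3) gives $\pi_v(\xi)=0$. This says that $\pi_v$ has rank
at most $2$ in the sense of Howe. By strong approximation $\pi_v$ is not a
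character, so its rank is $2$.

J.-S. Li \cite{Li} proved that an irreducible unitary representation of rank
$2$ of $\mathrm O(V_v)$, when the Witt index is at least $4$, is a twist by a
character of the theta lift of an irreducible unitary representation of
$\mathrm{SL}_2(\Q_v)$ or its double cover. So for some character $\chi_v$, the
representation $\pi_v\otimes\chi_v$ is a quotient of $\cS(V_v)$ and
corresponds to a unitary representation $\sigma_v$.

We claim that $\chi_v=1$ on $G(\Q_v)$. Our linear form on $\pi_v$ gives a
non-zero distribution on $V_v$ that transforms under $H_{x_0}N$ by
$\chi_v\cdot\psi((x_0,\cdot))$. Some orbit of this group must then carry such a
distribution \cite[\S6]{BZ}. Consider the orbit of $ae+u+be'$, with
$u\in V_{1,v}$. If $b=0$ and $u\notin\Q_vx_0$, the stabilizer contains
$n(u^\perp)$, on which the character is non-trivial. Every other orbit contains
a point fixed by $H_{x_0}$. So $\chi_v$ is trivial on $H_{x_0}(\Q_v)$. The
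claim follows, since $\chi_v$ factors through the spinor norm, which is
surjective on $H_{x_0}(\Q_v)$.

The unramified theta correspondence \cite{Ra}, \cite[Chapter 5]{MVW} now gives
$$L^S(s,\pi)=\prod_{j=0}^{m-4}\zeta^S\bigl(s-\tfrac m2+2+j\bigr)\cdot
\prod_{v\notin S}L(s,\sigma_v),$$
where $L(s,\sigma_v)$ is the standard factor of degree $2$ or $3$, up to a
quadratic twist. As $\sigma_v$ is unitary, the inverse roots of this factor
have absolute value at most $v$. So the last product converges absolutely for
$\Re s>2$. Hence $L^S(s,\pi)$ has a pole at $s=m/2-1$. \qed

\end{document}
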